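\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\eps{\varepsilon}
\def\la{\lambda}

\begin{document}

\title{The threshold for left-orderability of random groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a group with $n\geq2$ generators and $k$ random relators of length $L$ stops being left-orderable at $k=L^{1+o(1)}$. If $k\leq L/(\log L)^C$, it is left-orderable with overwhelming probability. If $k\geq CL$, then with overwhelming probability it has no non-trivial left-orderable quotients, and all its actions on the circle by homeomorphisms have image of order at most two.
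\end{abstract}

\section{Introduction}

We use a model of random groups in which the number of relators is an arbitrary function of their length.

\begin{defin}[cf. \cite{gromov,ollivier}]
Fix $n\geq2$ and let $F_n$ be free on $a_1,\ldots,a_n$. A \emph{random group with $k=k(L)$ relators at length $L$} is
$G=\langle a_1,\ldots,a_n\mid r_1,\ldots,r_k\rangle$,
where the $r_i$ are independent uniformly distributed reduced words of length $L$. A property holds \emph{with overwhelming probability} (\emph{w.o.p.}) if its probability tends to $1$ as $L\to\infty$.
\end{defin}

Constant $k$ gives the few-relator model, and $k=\lfloor(2n-1)^{dL}\rfloor$ gives Gromov's model at density $d$. A group is \emph{left-orderable} if it carries a total order invariant under left multiplication. Our starting point is the following theorem of Orlef.

\begin{thm}[\cite{orlef}]\label{old}
At every density $d\in(0,1)$, w.o.p.\ the only left-orderable quotient of a random group is the trivial one.
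\end{thm}

Theorem \ref{old} requires exponentially many relators. We show that linearly many suffice, also for actions on the circle, and that this is optimal up to a power of $\log L$.

\begin{thm}\label{main}
For every $n\geq2$ there is a constant $C$ with the following properties.
\begin{enumerate}[\rm(a)]
\item If $k\geq CL$, then w.o.p.\ every homomorphism $G\to\mathrm{Homeo}(S^1)$ has image of order at most $2$, and trivial image if $L$ is odd. In particular, $G$ has no non-trivial left-orderable quotients.
\item If $k\leq L/(\log L)^C$, then w.o.p.\ $G$ is left-orderable. In particular, it acts faithfully on the line and on the circle.
\end{enumerate}
\end{thm}

Order $2$ cannot be excluded in (a), because $G$ maps onto $\Z/2\Z$ when $L$ is even. We do not decide what happens for $k$ between $L/(\log L)^C$ and $CL$. The two classical models lie on opposite sides of this window.

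\begin{cor}
Few-relator random groups are w.o.p.\ left-orderable. Random groups at any density $d>0$ have w.o.p.\ no action on the circle with image of order greater than $2$.
\end{cor}

The second statement gives the one-dimensional case of Gromov's conjecture on actions of random groups on compact manifolds (cf. \cite[Conjecture 4.22]{furman}), with no smoothness assumed. For orientation-preserving $C^{1+\alpha}$ actions with $\alpha>\frac12$, finiteness of the image follows from Navas's theorem \cite{navas} at the densities where property (T) holds, now known to include all $d>\frac14$ \cite{oppenheim}. The first statement is known for $k=1$, since torsion-free one-relator groups are locally indicable \cite{brodskii}. For $k<n$ the group $G$ maps onto $\Z$, but for $k\geq n$ we know of no earlier construction of a non-trivial action on the line. In the triangular model, where $L=3$ and $n\to\infty$, the corresponding thresholds were found by Orlef \cite{orlef3}.

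For (a) we put an action in the harmonic coordinates of Deroin, Kleptsyn, Navas and Parwani \cite{dknp}. In these coordinates rounding errors do not grow on average, so all actions can be excluded by $e^{O(L)}$ finite tests. Union bounds over a limited family of tests are also used in \cite{dgp,orlef} and, for linear representations, in \cite{kl}.

For (b) we start from an explicit action of $F_n$ on the line whose random orbits coalesce, much as in Arratia's flow \cite{arratia}. Each relator then has a few places at which a very small change of one generator has a large effect on the relator. We use them to give every relator two fixed points per period. A contraction argument then makes all relators act trivially.

Section 2 contains this last argument, in the form of a criterion for left-orderability. Section 3 proves Theorem \ref{main}(a). The action of $F_n$ is introduced in Section 4 and modified in Section 5, and Section 6 finishes the proof of Theorem \ref{main}(b). Appendix A supplies the coalescence estimate.

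Throughout, groups act on the right, $q=2n-1$, and $L$ is large. The letters $c,C$ denote positive constants depending only on $n$. We view a random reduced word as a Markov chain, each letter being uniform among the $q$ letters that may follow the preceding one.

\section{Left orders}

We use three standard facts (see \cite{dnr}). Free groups are left-orderable. A countable left-orderable group acts faithfully on $\R$ by increasing homeomorphisms. A group acting on $\R$ by increasing homeomorphisms is left-orderable if the stabiliser of some point is.

Fix $M>0$. An action of $F_n$ on $\R$ by increasing homeomorphisms is \emph{periodic} if it commutes with translation by $M$. All constructions below are periodic, and disjointness is understood modulo $M$. An \emph{edge} leads from a point $x$ to $xs$, where $s$ is a letter, and is identified with its reverse.

\begin{defin}
Suppose that a cyclically reduced word $r=s_1\cdots s_m$ fixes points $x<x'<x+M$. The closed orbits $x_t=xs_1\cdots s_t$ and $x'_t=x's_1\cdots s_t$, where $t\in\Z/m\Z$, are the \emph{leaves} of $r$. The sequences of intervals $[x_t,x'_t]$ and $[x'_t,x_t+M]$ are its two \emph{bands}. Given $\ell$, a \emph{corridor} in a band consists of its intervals $I_0,\ldots,I_{2\ell+3}$ at consecutive times.

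A family of corridors is \emph{free} if all their intervals are pairwise disjoint, and no leaf of any relator meets any of these intervals, except for the two bounding leaves at the corresponding time.
\end{defin}

We shall assume the following small cancellation condition.
\begin{itemize}
\item[$(P_\ell)$] No word of length $\ell$ occurs at two different positions in the cyclic words $r_1^{\pm1},\ldots,r_k^{\pm1}$.
\end{itemize}

\begin{prop}\label{criterion}
Let $r_1,\ldots,r_k$ be cyclically reduced and satisfy $(P_\ell)$. Suppose that in some periodic action every $r_i$ has two leaves, and that the $2k$ bands contain corridors forming a free family. Then $G=\langle a_1,\ldots,a_n\mid r_1,\ldots,r_k\rangle$ is left-orderable.
\end{prop}

\begin{proof}
\emph{Step 1: collapsing the corridors.} Keep only the edges lying on leaves. In each corridor, with letters $u_j$ taking $I_{j-1}$ to $I_j$, collapse $I_1,\ldots,I_{2\ell+2}$ to points $e_1,\ldots,e_{2\ell+2}$. Let $u_1$ send all of $I_0$ to $e_1$, and let $u_{2\ell+3}^{-1}$ send all of $I_{2\ell+3}$ to $e_{2\ell+2}$. Call these two steps \emph{funnels}, and call the edge from $e_{\ell+1}$ to $e_{\ell+2}$ the \emph{neck}. Apart from the funnels, the letters act by strictly increasing partial maps.

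By freeness, only the two corridor letters are defined at $e_j$. In every other direction from $e_j$ attach a tree of new edges, following all reduced words of length at most $\max|r_i|$ and stopping a branch when it enters a funnel. Add these edges one at a time. Monotonicity confines each new endpoint to a non-empty open interval, so we can take it distinct from all earlier points.

Suppose we cross a neck using a letter of some relator other than the occurrence to which the neck belongs, and continue reading that relator forwards or backwards. By $(P_\ell)$, a path can follow $\ell$ consecutive edges of a corridor only at the corridor's own position in its own relator. So our path leaves the corridor before reaching its end, and stays in a tree until it enters a funnel. After a funnel it either leaves into a tree again or follows $\ell$ edges to the neck. Therefore:
\begin{itemize}
\item[$(*)$] the next neck on the path is reached through a funnel and at that neck's own position, and until then no funnel is used in reverse.
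\end{itemize}

\emph{Step 2: solving the relations.} Open each $e_j$ into $[e_j-\eps,e_j+\eps]$, with the leaves passing through its endpoints and the trees attached at its centre. Interpolate all edges affinely. This gives a periodic action. For a band $B$, let $E_B$ and $E'_B$ be the intervals at the two ends of its neck. Replace the map $E_B\to E'_B$ by an arbitrary increasing homeomorphism $\psi_B$, and put $\psi=(\psi_B)_B$. The leaves are unaffected. Following $B$ round the rest of its relator gives a homeomorphism $\Theta_B(\psi)\colon E'_B\to E_B$. We need $\psi_B=\Theta_B(\psi)^{-1}$ for every $B$.

A \emph{crossing} $\chi$ of $B$ is a time, other than that of its own neck, together with a neck, of a band $B'$ say, which interior points of $B$ traverse at that time. By freeness this neck lies entirely inside $B$. The two paths in $(*)$ issuing from it remain in $B$. They must therefore enter the corridor of $B$ at its own position, and cannot do so for the other band of the same relator. Thus the next neck in either direction is that of $B$.

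Along these paths all slopes are bounded independently of $\eps$, and the slope of a funnel is $O(\eps)$. Fix $\eps$ small. Then transport backwards from the entrance of $\chi$ to $E'_B$, and transport forwards from its exit to $E_B$, are $\frac12$-Lipschitz maps $\theta_\chi^-$ and $\theta_\chi^+$. They meet no other neck, and so do not depend on $\psi$. No orbit in $B$ has two crossings in one turn, so the images of the maps $\theta^-_\chi$ are pairwise disjoint, as are those of the maps $\theta^+_\chi$. On the image of $\theta_\chi^-$ we have
\[
\Theta_B(\psi)=\theta_\chi^+\circ\psi_{B'}^{\pm1}\circ(\theta_\chi^-)^{-1},
\]
and outside these images $\Theta_B(\psi)$ does not depend on $\psi$. Hence $\psi\mapsto(\Theta_B(\psi)^{-1})_B$ is a contraction for the complete metric
\[
\max_B\max\bigl(\|\psi_B-\tilde\psi_B\|_\infty,\ \|\psi_B^{-1}-\tilde\psi_B^{-1}\|_\infty\bigr).
\]
At its fixed point every relator acts trivially, and we obtain an action of $G$.

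\emph{Step 3: a free stabiliser.} A \emph{neck edge} is an edge from an interior point of some $E_B$ to its image under $\psi_B$. Define \emph{regular} edges inductively. Every edge that is not a neck edge is regular. A neck edge of $B$ is regular if all other edges on its closed orbit in $B$ are regular.

An endpoint of an irregular edge is the image under some $\theta_\chi^\pm$ of another such endpoint. For every $j$, these endpoints are thus covered by finitely many disjoint closed intervals of length at most $2^{1-j}\eps$, and so they form a nowhere dense set. By Baire's theorem, some orbit $x_0G$ avoids this set and the leaves.

Label the edges of $x_0G$ by elements of $F_n$, reversed edges getting inverse labels. An edge that is not a neck edge is labelled by its letter. A neck edge of $B$ is labelled so that the product round its closed orbit in $B$ is $1$. By induction, each label equals the letter of its edge in $G$. Every relator loop lies in a band, so its product is $1$. Multiplying labels therefore defines a homomorphism from the stabiliser of $x_0$ in $G$ to $F_n$, and its composite with $F_n\to G$ is the inclusion. The stabiliser is thus free, and $G$ is left-orderable.
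\end{proof}

\section{Random groups with many relators}

Let $F^+<F_n$ be the subgroup of words of even length. Let $\mu$ be the law of a product of two independent uniform letters, and $\Sigma$ its support. An action of $F^+$ on $\R$ by increasing homeomorphisms is \emph{harmonic} if $\sum_g\mu(g)\,xg=x$ for all $x$.

\begin{thm}[{\cite[Sections 6 and 8]{dknp}}]\label{harm}
If a quotient of $F^+$ acts on $\R$ by increasing homeomorphisms without a global fixed point, then it has a harmonic action without a global fixed point.
\end{thm}

Indeed, if there is a discrete orbit, the group maps onto $\Z$ and translations will do. Otherwise one collapses to a minimal action and applies the change of coordinates from \cite{dknp}. The area computation in the next proof also comes from that paper. For the circle, compare \cite{dkn}.

\begin{lem}\label{normal}
Suppose that a quotient $Q$ of $F^+$ has a non-trivial orientation-preserving action on the circle. Then there are $P\in[2,\infty]$ and a harmonic action of $F^+$ inducing an action of $Q$ on $Y=\R/P\Z$ (with $Y=\R$ if $P=\infty$), such that
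\begin{enumerate}[\rm(i)]
\item each $g\in\Sigma$ is $C$-bi-Lipschitz and moves points of $\R$ by at most $C$,
\item each point of $Y$ is moved a distance at least $1$ by some $g\in\Sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
If there is a global fixed point, apply Theorem \ref{harm} to a component of the complement of the fixed set. If there is a finite orbit with at least two points, replace the action by the corresponding action by rotations. If there is no finite orbit, take a $\mu$-stationary probability measure. It has no atoms, since the atoms of maximal mass would form a finite invariant set, and its support is invariant. Collapse the gaps of the support and use this measure as length.

In the last two cases we have a circle action of $Q$, without a global fixed point, for which length is stationary. Since $F^+$ is free, it lifts to an action of $F^+$ on $\R$. For any lift, $\sum\mu(g)\,xg-x$ is a constant $\delta$. The function
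\[
\mathcal A(x)=\sum_g\mu(g)\int_{xg^{-1}}^x(yg-x)\,dy
\]
has derivative $2\delta$ and is periodic, so $\delta=0$. Thus in all cases the action is harmonic and $\mathcal A$ is constant.

For $x<y$ we have $\mu(g)(yg-xg)\leq y-x$, which gives the bi-Lipschitz bound. Consequently $\mathcal A(x)$ is comparable to $\max_{g\in\Sigma}(xg-x)^2$. In particular $\inf_x\max_g\mathrm{dist}_Y(xg,x)$ is positive, and we rescale it to $1$. On the line this finishes the proof. On the circle, choose the lifts of the free basis $\{a_1s:s\neq a_1^{-1}\}$ of $F^+$ to move a minimising point by at most $1$. Every element of $\Sigma$ is a product of at most two basis elements or their inverses, so $\mathcal A\leq C$.
\end{proof}

Fix such an action. For $x\in\R$, extend the function $F(w)=xw$ from $F^+$ to words of odd length by averaging over neighbours in the Cayley tree. The extension is harmonic on the tree. If $w_t$ are the prefixes of a random reduced word, it follows that
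\[
H_t=\frac{qF(w_t)-F(w_{t-1})}{q-1}
\]
is a martingale. It has bounded increments and $|H_t-F(w_t)|\leq C$. Moreover, the average of a harmonic function over a sphere is its value at the centre. So for $x<y$ and a random reduced word $w$ of even length, conditioned on the letter preceding it,
\begin{equation}\label{mean}
\E(yw-xw)\leq C(y-x).
\end{equation}

\begin{lem}\label{spread}
Let $L$ be even, let $w$ be a random reduced word of length $L$, and put $\rho=\min(P,\sqrt L)$. Then $\P(\mathrm{dist}_Y(0w,0)\geq c_0\rho)\geq c_0$, where $c_0>0$ depends only on $n$.
\end{lem}

\begin{proof}
We claim that, from any current point $x$ and any last letter, some two continuations of length four have results at least $c$ apart in $Y$. Suppose that all results are $\eps$-close. Any two continuations $v,v'$ of length two can be followed by a common word of length two, so $xv$ and $xv'$ are $C\eps$-close. Given letters $s,s'$, choose $v$ that can be followed by both, and a letter $u$ that can follow both. Comparing $vsu$ with $vs'u$ shows that $ss'^{-1}$ moves $xv$ by at most $C\eps$. Thus one point is moved by at most $C\eps$ by all of $\Sigma$, and $\eps\geq c$. This proves the claim, and with it the lemma for bounded $\rho$.

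Since $F(w_t)=((q-1)H_t+F(w_{t-1}))/q$, the deviation of $F(w_{t+4})$ from its conditional mean at time $t$ is a linear combination of four increments of $H$ with bounded coefficients. By the claim, $H_{t+4}-H_t$ has conditional variance at least $c$ for even $t$.

Let $\xi$ be the increment of $H$ over the last $m$ letters, where $4\mid m$, and condition on the earlier letters. Then $\E\xi=0$, $\E\xi^2\geq cm$ and $\E\xi^4\leq Cm^2$. Hence, for suitable constants, each of the two events $c_1\sqrt m\leq\pm\xi\leq C_1\sqrt m$ has probability at least $c$. For large $\rho$, take $m<L$ comparable to $\rho^2$ with $C_1\sqrt m\leq P/8$. The values of $0w$ on one event are at distance at least $c_1\sqrt m$ in $Y$ from those on the other. So on one of the events $\mathrm{dist}_Y(0w,0)\geq c_1\sqrt m/2$.
\end{proof}

\begin{prop}\label{tests}
For even $L$ there is a family of at most $e^{CL}$ sets of reduced words of length $L$, each of probability at most $1-c_0/2$, with the following property. For every action as in Lemma \ref{normal}, one of these sets contains all words of length $L$ that fix $0\in Y$.
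\end{prop}

\begin{proof}
Take large constants $K$ and then $K_1$, and let $N=\lceil K_1L\rceil$. Put $\delta=P/N$ if $P\leq4K\sqrt L$, and $\delta=K\sqrt L/N$ otherwise. For $g\in\Sigma$ define maps of $\delta\Z$ by
\[
g^-(x)=\delta\lfloor xg/\delta\rfloor,\qquad g^+(x)=g^-(x)+\delta.
\]
Starting from $0$ and reading $w$ two letters at a time, we get sequences $x_t^-\leq0w_t\leq x_t^+$. In the first case, say that $w$ \emph{passes} if $[x_L^-,x_L^+]$ meets $P\Z$. In the second, say that it passes if this interval contains $0$ or one of the sequences leaves $[-K\sqrt L,K\sqrt L]$. Every word fixing $0\in Y$ passes.

After division by $\delta$, the test is determined by $|\Sigma|$ non-decreasing functions on at most $2N+1$ integers, with values in $[-CN,CN]$. So there are at most $C^N$ tests.

Introducing the rounding errors one at a time and applying \eqref{mean} to the remaining suffix gives
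\[
\E(x_L^+-x_L^-)\leq C\delta L\leq CK\rho/K_1.
\]
The quantity $H_t$ is a $C$-Lipschitz function of the current point, given the last letter. Computed along $x_t^\pm$, it therefore differs by at most $C\delta L$ from a martingale with bounded increments. By Kolmogorov's inequality, the probability of leaving the window in the second case is at most $C/K^2$. Lemma \ref{spread} now shows that $w$ passes with probability at most $1-c_0+C/K^2+CK/(c_0K_1)\leq1-c_0/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
Let $G^+$ be the image of $F^+$ in $G$, and suppose first that $L$ is even. If $G^+$ has a non-trivial orientation-preserving action on the circle, then all relators lie in one of the sets from Proposition \ref{tests}. This has probability at most $e^{CL}(1-c_0/2)^k$, which tends to $0$ if $k/L$ exceeds a large constant.

For odd $L$, use the products $r_{2i-1}r_{2i}$ which are reduced. There are w.o.p.\ at least $k/4$ of them, and they are independent uniform words of length $2L$, so the same conclusion holds.

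In particular $G^+$ has no quotient $\Z/2\Z$. Hence all its actions on the circle preserve orientation, and so are trivial. Finally, $G^+$ has index at most $2$ in $G$, and index $1$ if $L$ is odd. A left-orderable quotient of $G$ acts faithfully on the circle and is torsion-free, so it is trivial.
\end{proof}

\section{An action of the free group}

Let $\alpha$ be a large constant, and put
\[
\la=\log L,\qquad h=\la^{-\alpha},\qquad T=\lfloor h^6L\rfloor .
\]
Let $M$ be a multiple of $6$ nearest to $(h^3T)^{1/2}$, and put
\[
\eta=hM/T,\qquad T'=\lceil\la^4M^2\rceil .
\]
Then $M\eta\sim h^4$, $T'\sim\la^4h^3T$ and $\sqrt L\sim h^{-9/2}M$. The exponents in $\la^{O(1)}$ will never depend on $\alpha$, so any positive power of $h$ beats such a factor once $\alpha$ is large. We prove Theorem \ref{main}(b) for $k\leq h^{15}L$.

Let $f,g$ be the homeomorphisms of $\R$ which commute with translation by $6$ and interpolate affinely the values
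\[
f\colon\ 0\mapsto8,\ 1\mapsto10,\ 4\mapsto13,\ 6\mapsto14;\qquad
g\colon\ 0\mapsto8,\ 4\mapsto10,\ 6\mapsto14.
\]
The slope of $f+g$ is $\frac52$ on $[-2,1]$ and $\frac32$ on $[1,4]$. For $f^{-1}+g^{-1}$ these values are interchanged. Evaluating at $0$, we find $f+g+f^{-1}+g^{-1}=4\,\mathrm{id}$.

Choose $\sigma\colon\Z\to\{0,1\}$ of period $M/6$ such that
\begin{equation}\label{types}
\begin{gathered}
\text{if $6z\notin M\Z$, then among any $C\la$ consecutive integers}\\
\text{there is an $i$ with $\sigma_i\neq\sigma_{i+z}$.}
\end{gathered}
\end{equation}
A random $\sigma$ works, since $j$ consecutive equations $\sigma_i=\sigma_{i+z}$ include at least $j/2$ independent ones.

On $[6i,6i+6]$ let the pair $(a,b)=(a_1,a_2)$ act as $(f,g)$ if $\sigma_i=0$, and as $(g,f)$ if $\sigma_i=1$. Let the other generators act trivially. This is a periodic action with slopes in $\{\frac12,1,2\}$, in which $a$ and $b$ move every point to the right by between $6$ and $9$. The exchange of $f$ and $g$ preserves the pair of images of each point and the pair of its preimages, so $\sum_sxs=2nx$, the sum being over all letters.

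Call a word in $a,b$ \emph{positive}. After any letter, at least one positive letter is allowed, and after that every positive word is allowed.

\begin{lem}\label{words}
Let $I$ be an interval and $m\geq1$.
\begin{enumerate}[\rm(i)]
\item If $|I|\leq\frac14$, some positive word of length at most $m+2$ multiplies $|I|$ by at most $2^{-m}$.
\item If $|I|\leq2^{-2m}$, some positive word of length at most $2m$ multiplies $|I|$ by at least $2^{m-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) At most one letter is needed to bring $I$ into $[0,4]+6\Z$: any positive letter if $I$ meets $6\Z$, and otherwise the one acting as $f$. Then repeatedly apply the letter acting as $g$, which halves lengths and maps $[0,4]$ to $[8,10]$.

(ii) Preimages of integers under words of length at most $2m$ lie in $2^{-2m}\Z$. So we can pass to a subinterval of at least half the length with none of them in its interior. Now $f$ has slope $2$ on $[0,1]$, $g$ has slope $2$ on $[4,6]$, and $f$ maps $[1,4]$ isometrically onto $[10,13]$. Thus we can double the length with at most two letters, $m$ times in a row.
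\end{proof}

Let $s_1,s_2,\ldots$ be a random reduced word following a given letter $s_0$. An \emph{orbit} is a sequence with $x_t=x_{t-1}s_t$. Put
\[
H(x,s)=\frac{qx-xs^{-1}}{q-1}.
\]
The map $H(\cdot,s)$ commutes with translation by $M$, has slopes in $[\frac12,\frac54]$, and moves points by at most $\frac92$. Since $\sum_sxs=2nx$, the sequence $H(x_t,s_t)$ is a martingale along every orbit. Its increments are bounded. Their conditional variances are at least $c$, because one of $a,b$ and one of $a^{-1},b^{-1}$ are always allowed. In particular,
\begin{equation}\label{exit}
\text{an orbit leaves an interval of length $u\geq1$ in mean time at most $Cu^2$.}
\end{equation}

Write $d$ for the distance in $\R/M\Z$. The following is proved in Appendix \ref{app}.

\begin{prop}\label{green}
For two orbits, with $d_t=d(x_t,y_t)$, and for $0<u\leq1$,
\[
\sum_{t\geq0}\E\min(1,d_t/u)\leq C\la^2\bigl(\sqrt{d_0/u}+Md_0\bigr).
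\]
\end{prop}

A \emph{pseudo-orbit} is a sequence $y_t$ whose \emph{errors} $e_t=|y_t-y_{t-1}s_t|$ are at most $3\eta$. The \emph{upper} and \emph{lower envelopes} from a point are given by $y_t=y_{t-1}s_t\pm3\eta$. They bound every pseudo-orbit with the same starting point.

\begin{lem}\label{est}
Let $y_t,y'_t$ be pseudo-orbits adapted to the random word, with errors $e_t,e'_t$, and let $d_t=d(y_t,y'_t)$.
\begin{enumerate}[\rm(1)]
\item For a bounded stopping time $\tau$,
\[
\E|y_\tau-y'_\tau|\leq C|y_0-y'_0|+C\,\E\sum_{t\leq\tau}(e_t+e'_t).
\]
\item For $t\geq T'$ we have $\P(d_t\geq h^2M/2)\leq C\la^4h^2$. For two orbits, $\E d_t\leq CM^{-3}$.
\item For $1\leq R\leq h^{-2}$ and a bounded stopping time $\tau$,
\[
\E\,\#\{t<\tau:d_t\geq R\eta\}\leq C\la^2\Bigl(\sqrt{\tfrac{d_0}{R\eta}}+Md_0\Bigr)+C\la^2(R^{-1/2}+h^4)\,\E\tau .
\]
The first summand is always at most $C\la^2M^2$.
\item If $A\subset\R/M\Z$ is a fixed set of at most $h^8L$ points, then
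\[
\E\,\#\{t\leq2T:d(y_t,A)\leq2\eta/h\}\leq C\la^2hT.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) The difference $H(y'_t,s_t)-H(y_t,s_t)$ is comparable to $y'_t-y_t$. An exact step preserves its sign and its mean, and the errors change it by at most $\frac54(e_t+e'_t)$.

For (2) and (3), let $y^{(j)}$ be the orbit starting from $y_j$ at time $j$. Then
\[
d_t\leq d(y_t^{(0)},y_t'^{(0)})+\sum_{j=1}^t\bigl(d(y_t^{(j-1)},y_t^{(j)})+d(y_t'^{(j-1)},y_t'^{(j)})\bigr).
\]
Each term in the sum is the distance between two orbits which are at most $3\eta$ apart at time $j$.

(3) Apply the subadditive function $\min(1,\cdot/R\eta)$ and sum over $t<\tau$. Use Proposition \ref{green} for the first term and, conditionally at time $j$, for each $j<\tau$.

(2) By Proposition \ref{green}, two orbits come $M^{-3}$-close in mean time at most $C\la^2M^2$, from any initial state. By the Markov property they fail to do so by time $T'$ with probability at most $2^{-c\la^2}$. Part (1) then gives the second claim. For pseudo-orbits, start the decomposition above at time $t-T'$. This gives $\E d_t\leq C\eta T'\leq C\la^4h^4M$.

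(4) Compare $y_t$ with the orbit $x_t$ of an independent uniform point of $\R/M\Z$. The inverse of a uniform reduced word is uniform, so (1) gives $\P(x_t\in U)\leq C|U|/M$ for every finite union of intervals $U$. The $2h^{-2}\eta$-neighbourhood of $A$ has length at most $ChM$. Now use (3) with $R=h^{-2}$.
\end{proof}

Stopping at the first time when $|y_t-y'_t|$ exceeds a given level turns (1) into a maximal inequality. We use this without further comment.

\section{Switches in random relators}

Take $\ell=\lceil C\la\rceil$ with $C$ large. The usual union bound over pairs of positions shows that w.o.p.\ no word of length $\lfloor\ell/3\rfloor$ occurs twice in the words $r_i^{\pm1}$. In that case cyclic reduction deletes fewer than $\ell$ letters from each end of a relator, and the cyclic reductions satisfy $(P_\ell)$.

Set aside the first and last $\ell$ letters of every relator. Divide the rest into $O(h^{-6})$ \emph{blocks}, of lengths between $T$ and $2T$. Call the blocks alternately \emph{rising} and \emph{falling}.

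Consider a rising block $s_1\cdots s_m$. Let $x_t$ be the orbit with $x_0=0$, and let $t_0=\lceil T/3\rceil$. For $t_0\leq j\leq T/2$, let $\mathcal E_j$ be the event that the following three conditions hold.

\begin{enumerate}[(E1)]
\item The upper envelope from $x_{t_0}+h^2M$ and the lower envelope from $x_{t_0}-h^2M$, both started at time $t_0$, are within $\la^6\eta$ of $x_j$ at time $j$.

\item After time $j$ the block reads the following three words, which end at times $j_1,j_2,j_3$.
\begin{itemize}
\item The first is a positive word of length $O(\log\la)$, ending in $a$, which maps the $\la^6\eta$-neighbourhood of $x_j$ into the $\eta/4$-neighbourhood of $x_{j_1}$.
\item The second, called the \emph{tower word}, begins with $aaa$. It continues until the orbit first leaves $(x_{j_1}+1,\,x_{j_1}+100\ell)$, which must happen at the upper end and within $\la^3$ steps. It ends with one further letter $a$.
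\item The third is a positive word of length $O(\log\la)$ which maps $[x_{j_2},x_{j_2}+\eta/2]$ onto an interval of length at least $2\la^7\eta$.
\end{itemize}
The first and third words are chosen once and for all, using Lemma \ref{words}, as functions of the current point and last letter.

\item Let $y$ be the upper envelope from $x_{j_3}$ and $y'$ the lower envelope from $x_{j_3}+\la^7\eta$, both started at time $j_3$. Then $y'_t-y_t>2\la^6\eta$ for $j_3\leq t\leq m$, and
\[
y_m\leq x_m+h^2M/2,\qquad y'_m\geq x_m+M-h^2M/2.
\]
\end{enumerate}

For a falling block, use $[x_{j_2}-\eta/2,x_{j_2}]$ in (E2) and reverse the order of $\R$ in (E3). The proofs for the two kinds of blocks are the same.

Note that $j_3\leq j+\la^4$ and that the tower word has length at least $10\ell$. Among $x_j,\ldots,x_{j_3}$, each of the points $x_{j_1},x_{j_2}$ is at distance at least $1$ from all the others.

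A block is a \emph{candidate} if some $\mathcal E_j$ occurs. This depends only on the letters of the block.

\begin{lem}\label{cand}
Given the preceding letter, a block is a candidate with probability at least $h\la^{-O(1)}$. Given its first $j_3$ letters, {\rm(E3)} has probability at most $C\la^7\eta/M$.
\end{lem}

\begin{proof}
The last claim follows from Lemma \ref{est}(1), because (E3) forces two orbits at distance $\la^7\eta$ to separate by $M/2$.

By Lemma \ref{est}(1), the envelopes in (E1) stay within $M/2$ of $x_t$ with probability $1-O(h)$. By Lemma \ref{est}(3) with $R=\la^6$, the expected number of $j$ for which (E1) fails is then $o(T)$.

Given the first $j$ letters, (E2) has probability at least $\la^{-O(1)}$. Indeed, its prescribed letters number $O(\log\la)$. Optional stopping of $H$ gives exit at the upper end with probability at least $c/\la$. By \eqref{exit} and the Markov property, the exit takes more than $\la^3$ steps with probability at most $2^{-c\la}$.

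For (E3), let $\tau$ be the number of steps after $j_3$ until $y'-y$ leaves $(2\la^6\eta,\,M-2\la^6\eta)$. Apply Lemma \ref{est}(3), with $R=\la^6$, to truncations of $\tau$, and absorb the last term into the left side. We obtain $\E\tau\leq C\la^{5/2}$. From an arbitrary initial state the same argument gives $\E\tau\leq C\la^2M^2$, so $\P(\tau>T')\leq2^{-c\la^2}$.

The difference $H(y'_t,s_t)-H(y_t,s_t)$ starts at a value at least $\la^7\eta/2$, and the errors lower its mean at exit by at most $C\la^{5/2}\eta$. Its value is at most $3\la^6\eta$ at the lower exit and at most $CM$ at the upper one. Hence the upper exit occurs within $T'$ steps with probability at least $c\la^7\eta/M$.

We always have $y_t\geq x_t$ and $y'_t\leq x_t+M$. So at the upper exit both $y_t-x_t$ and $x_t+M-y'_t$ are at most $2\la^6\eta$. By Lemma \ref{est}(1) and (2), with probability at least $\frac12$ both then remain below $M/4$ and end below $h^2M/2$. Altogether,
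\[
\sum_j\P(\mathcal E_j)\geq\la^{-O(1)}T\eta/M=h\la^{-O(1)}.
\]

If $\mathcal E_j$ occurs, then for $t\geq j_3$ the upper envelope in (E1) is at least $y'_t>x_t+2\la^6\eta$, so $\mathcal E_t$ fails. Thus at most $\la^4+1$ of the events occur simultaneously, and the lemma follows.
\end{proof}

For a candidate, take the least $j$ for which $\mathcal E_j$ occurs. Its \emph{trace} is $\{x_j,\ldots,x_{j_3}\}\subset\R/M\Z$, and its two \emph{zones} are
\[
Z=[x_{j_1}-\eta/2,\,x_{j_1}+\eta/2],\qquad Z'=[x_{j_2}-\eta/2,\,x_{j_2}+\eta/2].
\]
Let $A$ be the union of all traces in all relators. Then $|A|\leq Ckh^{-6}\la^4\leq h^8L$.

\begin{defin}
A candidate is a \emph{switch} if its trace is at distance more than $2\eta/h$ from the traces of all candidates in other relators and in earlier blocks of the same relator.
\end{defin}

From now on only zones of switches are considered. They are pairwise disjoint. For each switch let $o=x_{j_1}$ be the centre of $Z$.

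Perturb the action periodically, changing each letter by at most $\eps_0=2^{-L}$, so that the following holds. In the Schreier graph on $\R/M\Z$, the balls of radius $2L$ about the points $o$ and the endpoints of the zones are pairwise disjoint trees. To achieve this, choose the finitely many edges one at a time, near their old positions and with new endpoints, and interpolate.

The perturbed orbit of $o$ along the tower word is the \emph{tower} of the switch. It ends at an interior point $o'$ of $Z'$, and its intermediate vertices lie outside all zones. The points $o,o'$ and the endpoints of the zones are called \emph{marked}.

For small $\eps$, let $\varphi_\eps$ be the identity outside the zones. On zones $Z=[z_-,z_+]$ and $Z'=[z'_-,z'_+]$, let it fix the endpoints and interpolate affinely the values
\[
z_-+\eps\mapsto o-\eps,\quad z_+-\eps\mapsto o+\eps,\qquad
o'-\eps\mapsto z'_-+\eps,\quad o'+\eps\mapsto z'_+-\eps .
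\]
As $\eps\to0$, the graphs of $\varphi_\eps$ converge to a monotone relation $\Phi$. It collapses $Z$ to $o$ and expands $o'$ to $Z'$. At unmarked points $\Phi^{\pm1}$ is single-valued and is the locally uniform limit of $\varphi_\eps^{\pm1}$. At unmarked points of zones its value is marked.

A \emph{path} along a word is obtained by applying the perturbed letters, with a step by $\Phi$ after each $a$ and a step by $\Phi^{-1}$ before each $a^{-1}$. The \emph{upper} and \emph{lower paths} always take the largest and the smallest possible value. They define non-decreasing maps commuting with translation by $M$.

The words orbit and envelope continue to refer to the unperturbed action. A path is a pseudo-orbit, and its error is at most $\eps_0$ unless the step begins within $2\eta$ of $A$. So it is bounded by the \emph{$A$-envelopes}
\[
y_t=y_{t-1}s_t\pm e(y_{t-1}),\qquad
e(y)=\max\bigl(\eps_0,\ \min(3\eta,\,4\eta-d(y,A)/2)\bigr).
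\]
These steps are monotone, because $e$ is $\frac12$-Lipschitz.

Follow the orbit of $0$ through all the blocks of a relator. For a given block, let $X$ and $X^*$ be its positions at the beginning and at the end, and let $J=[X-h^2M,\,X+h^2M]$. The envelopes \emph{from $J$} are the upper one from its right endpoint and the lower one from its left endpoint.

\begin{defin}
A non-candidate block is \emph{good} if the $A$-envelopes from $J$ end within $h^2M$ of $X^*$. A candidate is \emph{good} if it is a switch and, for some $z\in M\Z$,
\begin{enumerate}[(G1)]
\item the envelopes from $J$ are within $h^2M$ of $x_{t_0}+z$ at time $t_0$,
\item $|X^*-x_m-z|\leq h^2M/2$.
\end{enumerate}
All other blocks are \emph{bad}.
\end{defin}

\begin{lem}\label{switch}
In a good switch, every path starting in $J$ runs through the tower from $o+z$ to $o'+z$. If it then takes the lower, respectively upper, endpoint of $Z'+z$, it ends within $h^2M$ of
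\begin{itemize}
\item $X^*$, respectively $X^*+M$, if the block is rising,
\item $X^*-M$, respectively $X^*$, if the block is falling.
\end{itemize}
\end{lem}

\begin{proof}
Translate so that $z=0$, and consider a rising block. By (G1) and (E1), the path is within $\la^6\eta$ of $x_j$ at time $j$. Until time $j_3$ it stays within $\la^{O(1)}\eta\leq\eta/h$ of $x_t$. It therefore meets no zones except $Z$ at time $j_1$ and $Z'$ at time $j_2$, and the errors $\eps_0$ have negligible effect. By (E2) it enters the interior of $Z$, and so follows the tower.

At time $j_3$, the path leaving from the upper endpoint of $Z'$ lies in $[x_{j_3}+\la^7\eta,\,x_{j_3}+M]$. It therefore ends in $[y'_m,\,y_m+M]$. The path leaving from the lower endpoint lies in $[x_{j_3}+\la^7\eta-M,\,x_{j_3}]$ at time $j_3$, and ends in $[y'_m-M,\,y_m]$. Now use (E3) and (G2).
\end{proof}

\begin{lem}\label{count}
W.o.p.\ every relator has the following properties.
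\begin{enumerate}[\rm(i)]
\item It has at least $h^{-5}\la^{-O(1)}$ candidates of each kind.
\item It has at most $h^{-9/2}$ bad blocks.
\item In each block, the envelopes from $J$ end within $\la^2M$ of $X^*$.
\item The orbit of $0$ ends the last block within $\la\sqrt L$ of $0$.
\end{enumerate}
\end{lem}

\begin{proof}
It suffices to bound each failure probability by $o(1/L)$ for a single relator. Part (i) follows from Lemma \ref{cand} and Chernoff's bound, and (iv) from Azuma's inequality.

For (iii), consider the difference between an envelope and the orbit of $X$. When it first passes a multiple of $M$, it overshoots by at most $C$. By Lemma \ref{est}(1) and periodicity, it passes the next multiple within the block with conditional probability at most $C(1+\eta T)/M\leq\frac12$. So (iii) fails in a given block with probability $O(2^{-\la^2})$.

For (ii) we show that, for any set $S$ of blocks of the relator, each of the events
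\begin{center}
``all blocks of $S$ are bad candidates'',\\
``all blocks of $S$ are bad non-candidates''
\end{center}
has probability at most $(\la^{O(1)}h^2)^{|S|}$. A union bound over sets of size $\lceil h^{-9/2}/2\rceil$ then proves (ii), as there are $O(h^{-6})$ blocks.

\emph{Candidates.} Condition on the other relators and on all earlier letters. By Lemma \ref{est}(1) and (2), with probability $1-O(h)$ there is a $z$ satisfying (G1). Given the first $t_0$ letters, the block is a candidate with probability at most $CT\la^7\eta/M=C\la^7h$, by Lemma \ref{cand}. So being a candidate and failing (G1) has probability at most $\la^{O(1)}h^2$.

The probability that (G1) holds and (G2) fails is at most $CM^{-3}/(h^2M)\leq h^2$, by Lemma \ref{est}(2) at time $t_0$ followed by Lemma \ref{est}(1).

If a candidate is not a switch, then some $x_t$ with $j\leq t\leq j_3$ is within $2\eta/h$ of the traces already exposed, and (E3) occurs afterwards. Sum over $j$ and $t$, using Lemma \ref{est}(4) and Lemma \ref{cand}. The probability is at most
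\[
C\la^4\cdot\la^2hT\cdot\la^7\eta/M=\la^{O(1)}h^2.
\]
Multiplying these conditional bounds over $S$ gives the first estimate.

\emph{Non-candidates.} Condition on all letters outside $S$, in all relators. On the event in question, $A$ equals the set $A_S$ of traces coming from blocks outside $S$, and this set is now fixed. Expose the blocks of $S$ in order. The conditional law of each has bounded density with respect to the uniform law, and its starting point $X$ is already known.

By Lemma \ref{est}(4), an $A_S$-envelope has expected total error at most $C\la^2hT\eta=C\la^2h^2M$. By Lemma \ref{est}(1), it ends within $M/2$ of $X^*$ except with probability $C\la^2h^2$. By Lemma \ref{est}(2), it then ends within $h^2M$ of $X^*$ except with probability $C\la^4h^2$. This gives the second estimate.
\end{proof}

\begin{prop}\label{steer}
W.o.p.\ every cyclically reduced relator has the following properties.
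\begin{enumerate}[\rm(a)]
\item In one turn round it, starting at any step and at any point, the upper path moves at least $5M$ to the right and the lower path at least $5M$ to the left.
\item It contains three good switches separated only by good non-candidate blocks.
\end{enumerate}
\end{prop}

\begin{proof}
Assume the conclusions of Lemma \ref{count}, and follow the upper path from $0$ through the blocks. By monotonicity, at the start of each block it is at least $X-h^2M+z$, where $z\in M\Z$ is updated as follows. A good rising switch increases $z$ by $M$, by Lemma \ref{switch}. Other good blocks leave $z$ unchanged. A bad block decreases it by at most $(\la^2+1)M$. The letters outside the blocks contribute $O(\ell)$. The displacement in one turn is thus at least
\[
\bigl(h^{-5}\la^{-O(1)}-C\la^2h^{-9/2}\bigr)M\geq10M.
\]

By monotonicity and periodicity, $N$ turns give a displacement of at least $10NM$. If one turn from some other step and point gave less than $5M$, then $N$ turns from there would give at most $5NM$, a contradiction for large $N$. The lower path is treated in the same way, and this proves (a).

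The bad blocks leave at most $h^{-9/2}+1$ runs of good blocks. Together these contain at least $h^{-5}\la^{-O(1)}$ switches, and (b) follows.
\end{proof}

\section{Closing the orbits}

Assume $(P_\ell)$ and the conclusions of Proposition \ref{steer}. Call a vertex of a tower \emph{central} if it is at least $\ell$ edges away from both ends. The \emph{own position} of a tower is the occurrence of its word in its own block.

\begin{lem}\label{generic}
Follow a path forwards or backwards along a relator, for at most one turn. Suppose that it starts at a marked point just after a step by $\Phi^{\pm1}$, and that it takes an endpoint of a zone whenever it has a choice. Then it can visit a central vertex, or arrive at a marked point just before a step by $\Phi^{\pm1}$, only by running along a tower at its own position.
\end{lem}

\begin{proof}
Between consecutive steps by $\Phi^{\pm1}$ inside zones, the path is a non-empty reduced edge path in the Schreier graph, starting at a marked point. The balls of radius $2L$ are disjoint trees. So the path can reach a central vertex or another marked point only by starting at $o$ or $o'$ and following at least $\ell$ edges of that tower. Now apply $(P_\ell)$.
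\end{proof}

Thus such a path has a choice only at the end of a tower traversed at its own position: at $o'$ going forwards, and at $o$ going backwards.

\begin{proof}[Proof of Theorem \ref{main}(b)]
Fix a relator, with switches $\kappa_1,\kappa_2,\kappa_3$ as in Proposition \ref{steer}(b). Start two paths $\gamma,\gamma'$ at the end $o'_1$ of the tower of $\kappa_1$. Let $\gamma$ take the lower endpoint at $\kappa_1$ and the upper one at $\kappa_2$, and let $\gamma'$ make the opposite choices. By Lemma \ref{switch}, they run through the tower of $\kappa_2$ with $\gamma'=\gamma+M$, and through that of $\kappa_3$ with $\gamma'=\gamma$.

\emph{Closing the paths.} Let $\pi$ be the path which, one turn later, runs through the tower of $\kappa_1$ to the same point $o'_1\in\R$. We construct it backwards, always choosing lower endpoints.

Compare $\pi$ with $\gamma$ at the end of the tower of $\kappa_3$. If they are equal, both run through that tower. Suppose that $\gamma<\pi$ there; the other case is symmetric. Continue $\gamma$ as the upper path. It then lies exactly $M$ below the upper path from $o'_1$, so by Proposition \ref{steer}(a) it finishes above $\pi$.

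All steps are monotone relations, so $\gamma$ and $\pi$ must meet. At their first meeting two distinct points have the same image. This is therefore a step by $\Phi^{\pm1}$ whose value is marked. By Lemma \ref{generic} applied to $\pi$, that value is the beginning $o$ of a tower at its own position, and both paths run through this tower.

In all cases we follow $\gamma$ up to the common tower and $\pi$ after it. Continue $\gamma'$ from $\kappa_3$ in the same way. We have obtained two closed paths in $\R$, which coincide from the tower of $\kappa_3$ round to that of $\kappa_1$. Do this for every relator.

\emph{Passing to homeomorphisms.} Cut the closed paths by deleting a middle edge of every tower traversed at its own position. Each resulting arc contains one endpoint of a zone at which a choice was made; call it the \emph{root} of the arc. Replace $\Phi$ by $\varphi_\eps$. This gives a periodic action of $F_n$, in which $a$ acts by its perturbed map followed by $\varphi_\eps$.

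Move each root by $\eps$ into its zone, and take its orbit in this action over the time interval of the arc. The step which involved the choice now joins the root to $o\pm\eps$ or $o'\pm\eps$. By Lemma \ref{generic}, all other steps by $\Phi^{\pm1}$ are applied at unmarked points. Hence these orbits converge to the arcs as $\eps\to0$.

Fix $\eps$ small. On the arcs shared by $\gamma$ and $\gamma'$, move the root of $\gamma'$ very slightly to the right. Then $\gamma<\gamma'<\gamma+M$ on all arcs, because this holds at the roots.

At each deleted edge, one or two orbits arrive near its initial vertex and the corresponding orbits depart near its terminal vertex, in the same order. By Lemma \ref{generic}, no arc of any relator comes near these vertices at another time. We may therefore redefine the generator labelling the edge on a small neighbourhood, so as to join the orbits without affecting any arc. Now each relator has two leaves $\gamma<\gamma'<\gamma+M$.

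Along the tower of $\kappa_1$ the band $[\gamma,\gamma']$ is arbitrarily thin. Along the tower of $\kappa_2$ the same is true of $[\gamma',\gamma+M]$. Choose $2\ell+4$ consecutive central vertices in each of these towers. All the chosen vertices are distinct, and by Lemma \ref{generic} the closed paths visit them only at their own positions. The corresponding corridors thus form a free family. By Proposition \ref{criterion}, $G$ is left-orderable.
\end{proof}

\appendix

\section{Coalescence of two orbits}\label{app}

We prove Proposition \ref{green}. We may assume that $x_0<y_0<x_0+M$. Put
\[
\Gamma_t=H(y_t,s_t)-H(x_t,s_t),\qquad \delta(\Gamma)=\min(\Gamma,M-\Gamma).
\]
Then $\Gamma_t$ is a martingale in $(0,M)$, and $\frac12d_t\leq\delta(\Gamma_t)\leq\frac54d_t$.

\begin{lem}\label{escape}
There is $T_0\leq C\la^2$ such that, from any initial state, with probability at least $c$ we have $|\Gamma_t-\Gamma_0|\geq c\min(1,\delta(\Gamma_0))$ for some $t\leq T_0$.
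\end{lem}

\begin{proof}
If $d_0\leq\frac1{10}$, then Lemma \ref{words}(i) gives an allowed word of bounded length which divides $d_0$ by at least $16$. This suffices.

Suppose that $d_0>\frac1{10}$, and let $z$ be an integer nearest to $\Gamma_0/6$. Call an integer $i$ \emph{suitable} if $6z\in M\Z$ or $\sigma_i\neq\sigma_{i+z}$. By \eqref{types} and \eqref{exit}, with probability at least $\frac12$ the orbit $x_t$ visits $[6i-300,\,6i-291]$ for some suitable $i$ within $C\la^2$ steps.

From there a positive word of bounded length takes it to within $10^{-3}$ of $6i+4$. Indeed, at most two letters bring it into $[0,4]+6\Z$. Each subsequent application of $g$ advances it by one cell and halves its distance from the point $4$ of the cell. So with probability at least $c$ we reach such a position at a time $t\leq C\la^2$, with a positive last letter.

If $|\Gamma_t-\Gamma_0|\geq10^{-3}$, we are done. Otherwise $d_t\geq\frac1{30}$, and $|y_t-x_t-\Gamma_0|<1.6$. The latter holds because the displacement of any one letter varies by at most $3$, so that $|\Gamma_t-(y_t-x_t)|\leq3/(q-1)$.

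Put $D(x)=xa-xb$. Then $|D|=f-g$ attains its maximum $3$ exactly on $4+6\Z$, with slopes $\frac12$ and $-\frac32$ on the two sides. If $y_t$ is at least $10^{-2}$ away from $4+6\Z$, it follows that $|D(x_t)-D(y_t)|\geq3\cdot10^{-3}$.

If instead $y_t$ is within $10^{-2}$ of $4+6\Z$, then the nearby point must be $4+6(i+z)$, and $d_t\geq\frac1{30}$ forces $6z\notin M\Z$. Hence $\sigma_i\neq\sigma_{i+z}$, so $D(x_t)$ and $D(y_t)$ have opposite signs, and the same inequality holds.

Both $a$ and $b$ are allowed as the next letter. The two resulting values of $\Gamma_{t+1}$ differ by $\frac q{q-1}|D(x_t)-D(y_t)|$. One of them is therefore at least $10^{-3}$ away from $\Gamma_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{green}]
Let $\Psi$ be the concave function on $[0,M]$ which vanishes at the endpoints and satisfies
\[
-\Psi''(\Gamma)=\bigl(u+\min(1,\delta(\Gamma))\bigr)^{-2}.
\]
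Integrating, we get
\[
0\leq\Psi(\Gamma)\leq\log(1+\delta(\Gamma)/u)+M\delta(\Gamma)\leq\sqrt{\delta(\Gamma)/u}+M\delta(\Gamma).
\]

Suppose that $d_0\geq u$, and let $\delta_0=\min(1,\delta(\Gamma_0))\geq u/2$. Within distance $\delta_0/2$ of $\Gamma_0$ we have $-\Psi''\geq c\delta_0^{-2}$. So wherever $|\Gamma-\Gamma_0|\geq c\delta_0$, the graph of $\Psi$ lies below its tangent at $\Gamma_0$ by at least a positive constant.

Stop at the first time provided by Lemma \ref{escape}, or at $T_0$ if there is none, and use that $\Psi(\Gamma_t)$ is a supermartingale. This gives $\E\Psi(\Gamma_{T_0})\leq\Psi(\Gamma_0)-c$. By the Markov property, for every initial state and every $t$,
\[
\E\Psi(\Gamma_{t+T_0})\leq\E\Psi(\Gamma_t)-c\,\P(d_t\geq u).
\]
Summing over $t$ yields
\[
\sum_t\P(d_t\geq u)\leq CT_0\Psi(\Gamma_0)\leq C\la^2\bigl(\sqrt{d_0/u}+Md_0\bigr).
\]
Finally, replace $u$ by $vu$ and integrate over $v\in(0,1)$.
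\end{proof}

\end{document}
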